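\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\Cl}{\mathscr{C}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Di}{\mathcal{D}}
\newcommand{\Arm}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{dfn}{Definition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\title{Large deviations of finite clusters in level-set percolation\\ of the Gaussian free field}
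\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the cluster $\Cl$ of the origin in the excursion set above level $h$ of the Gaussian free field on $\Z^d$, $d\ge3$. For every $h$ other than the critical level $h_*$, we prove a Large Deviation Principle for the macroscopic density of $\Cl$ on the event that it is finite. The proof rests on an averaging theorem for the cluster of a controlled field. We deduce that $\pr(n\le|\Cl|<\infty)=\exp(-(J+o(1))n^{(d-2)/d})$, with a formula for $J$ in terms of the percolation probability, and that a large finite cluster fills a Euclidean ball with a radial density. This is the free-field counterpart of the Wulff construction. In contrast with independent percolation, the result holds on both sides of the transition, and the rate function depends on the level only through $|h-h_*|$.
\end{abstract}

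\section{Introduction}\label{intro}

This paper is about the probability of large finite clusters in the percolation model
\begin{equation}\label{model}
\left\{\begin{aligned}
&\varphi=(\varphi_x)_{x\in\Z^d}\text{ is a centered Gaussian field with }\ex[\varphi_x\varphi_y]=g(x,y),\\
&\Cl\text{ is the connected component of the origin in }\{x\in\Z^d:\varphi_x\ge h\},
\end{aligned}\right.
\end{equation}
where $d\ge3$, $h\in\R$ and $g$ is the Green function of simple random walk. The field $\varphi$ is the Gaussian free field. Its correlations decay like $|x-y|^{2-d}$ and are not summable, which makes \eqref{model} a basic example of percolation with long-range dependence.

The typical behavior is described by the percolation probability $\theta(h)=\pr(|\Cl|=\infty)$ and the critical level $h_*=\sup\{h:\theta(h)>0\}$. It is known from \cite{BLM,RS,DPR} that $0<h_*<\infty$. Duminil-Copin, Goswami, Rodriguez and Severo \cite{DGRS} proved that the transition is sharp, so that large finite clusters are rare at every level $h\ne h_*$. One then wants to know how rare they are and what they look like.

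For independent percolation these questions are classical. The tail $\pr(n\le|\Cl|<\infty)$ is exponential in $n$ in the subcritical phase and in $n^{(d-1)/d}$ in the supercritical phase \cite{Grimmett}. In the latter case the exact constant and the limiting shape are given by the Wulff construction, established by Alexander, Chayes and Chayes \cite{ACC} in the plane and by Cerf \cite{Cerf1,Cerf2} in higher dimensions.

For the free field, macroscopic deviations are produced by slowly varying shifts of the field, and their cost has the order of a capacity. This picture goes back to Bolthausen and Deuschel \cite{BoDe}. Together with \cite{DGRS}, it has led to exact asymptotics in the supercritical phase for the disconnection of a given body \cite{Sz15,Ni,CN} and for the appearance of a macroscopic hole \cite{Sz19}. Goswami, Rodriguez and Severo \cite{GRS} studied the radius of a finite cluster and showed that in $d=3$ its tail is $\exp(-(\frac\pi6(h-h_*)^2+o(1))r/\log r)$; see \cite{MS} for other Gaussian fields. For the volume, the best result known to us is due to Panagiotis and Severo \cite{PS}. They proved that the capacity of a finite cluster has an exponential tail, which gives
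\begin{equation}\label{PSbound}
\pr(n\le|\Cl|<\infty)\le C\exp\big(-c\,n^{(d-2)/d}\big),\qquad h\ne h_*,
\end{equation}
with an unspecified constant $c>0$. The optimal constant cannot be read from the results on holes. The cheapest hole is made by bringing a whole ball to the critical level, whereas a finite cluster must also percolate inside the region that it occupies.

Our aim is to find the optimal constant in \eqref{PSbound} and the shape of the cluster that achieves it. We prove that for all $d\ge3$ and $h\ne h_*$,
\begin{equation}\label{headline}
\lim_{n\to\infty}\frac{\log\pr(n\le|\Cl|<\infty)}{n^{(d-2)/d}}
=-\min_{\substack{w\in H^1_0(\B)\\ w\ge0}}\;
\frac{(d-2)\sigma_d\,(h-h_*)^2+\int_{\B}|\nabla w|^2}{4d\,\big(\int_{\B}\theta(h_*-w)\big)^{(d-2)/d}},
\end{equation}
where $\B$ is the Euclidean unit ball and $\sigma_d$ is the area of its boundary. This follows from a Large Deviation Principle (LDP) for the rescaled density of $\Cl$.

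The method is adapted from the work of Gailus and Gasteratos \cite{GG} on slow-fast systems driven by a fractional Brownian motion with Hurst index above $1/2$, which builds on \cite{DE,DS}. There, a variational representation turns the LDP into a question about a controlled system, and the limits of that system are described by viable pairs. The control of the long-memory noise acts through a fractional integral. It therefore cannot follow the fast variable, and the rate function involves only the plain average of the coefficient that it multiplies. In our setting the control acts through the square root of the Green function, the fast variable is the microscopic percolation configuration, and the averaged coefficient is $\theta$.

Two difficulties have no counterpart in \cite{GG}. First, membership in $\Cl$ is not a local property. Averaging tells us where the controlled field is supercritical, but not which supercritical regions belong to the cluster. We record this information by reflecting the control about the critical level on the regions that do not belong to it (Lemma \ref{reflect}). The reflected function has jumps, but they are so few that they can be smoothed at no cost. This step takes the place of the solidification estimates \cite{NS} used for disconnection problems. Second, the control may depend on the field, so local uniqueness of large clusters can fail for the controlled field. The cluster may then have long sparse parts, which we discard using the capacity bound of \cite{PS}.

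As far as we know, neither the existence of the limit in \eqref{headline} nor the shape of the cluster was previously known in either phase. We obtain an LDP with an explicit rate function (Theorem \ref{main2}, Proposition \ref{explicit}), the asymptotics \eqref{headline} and a shape theorem (Theorem \ref{main3}), and a law of large numbers for the largest finite cluster in a box (Corollary \ref{largest}). Variational problems constrained by a percolation probability appeared earlier in Sznitman's work on excess disconnection by random interlacements; see \cite{Sz23}. Deducing exponential bounds from the stability of a typical Gaussian sample under all shifts of bounded norm is also the strategy of Nazarov and Sodin \cite{NaSo} for nodal domains.

Section \ref{prelim} fixes the notation and states the percolation results on which we rely. Section \ref{results} introduces the controlled cluster and contains the main theorems. Section \ref{tight} gives a priori estimates for the controlled cluster, and Section \ref{limit} identifies its macroscopic behavior. The LDP is proved in Section \ref{ldp}. In Section \ref{compare} we compute the rate function, prove \eqref{headline} and the shape theorem, and compare with the independent case. Section \ref{conc} lists questions that remain open, and Appendix \ref{app} contains two deferred proofs.

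\section{Notation, assumptions and preliminaries}\label{prelim}

We set $\gamma=(d-2)/d$. The symbol $|\cdot|$ denotes cardinality for subsets of $\Z^d$ and Lebesgue measure for subsets of $\R^d$. Lattice paths are nearest-neighbor paths. Lattice distances and diameters refer to the supremum norm, and $B(x,r)\subset\Z^d$ is the closed ball for that norm. Constants $c,C$ may depend on $d$ and $h$. Further dependence is shown by subscripts or stated.

\subsection{Function and measure spaces}

Let $\dot H^1$ be the completion of $C_c^\infty(\R^d)$ for the norm $\|\nabla F\|_2$, and put
\[
\Di(F)=\frac1{4d}\int_{\R^d}|\nabla F|^2 .
\]
Bounded sequences in $\dot H^1$ have subsequences that converge weakly and almost everywhere. The Sobolev inequality gives
\begin{equation}\label{sobolev}
\|F\|_{2/\gamma}^2\le C\Di(F),\qquad |\{|F|\ge t\}|\le\big(C\Di(F)/t^2\big)^{1/\gamma}\quad(t>0).
\end{equation}

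The space of densities is $\mathcal X=\{\rho\in L^1(\R^d):0\le\rho\le1\}$. Distances in $\mathcal X$ are measured in the bounded Lipschitz norm
\[
\|\rho\|_*=\sup\Big\{\int\rho\psi:\ |\psi|\le1,\ \mathrm{Lip}(\psi)\le1\Big\}.
\]
Clearly $|\int\rho-\int\rho'|\le\|\rho-\rho'\|_*\le\|\rho-\rho'\|_1$. If $\rho_k\to\rho$ weakly-$*$ in $L^\infty$ and $\int\rho_k\to\int\rho$, then $\|\rho_k-\rho\|_*\to0$. If $\rho,\rho'\in\mathcal X$ have the same integral on each cube of a grid of mesh $r$, then
\begin{equation}\label{grid}
\|\rho-\rho'\|_*\le\sqrt d\,r\int\rho .
\end{equation}

\subsection{The free field and its Cameron--Martin space}

We use the bound $g(x,y)\le C(1+|x-y|)^{2-d}$. The capacity of a finite set $Y\subset\Z^d$ is
\begin{equation}\label{capdef}
\cp(Y)=\sup\Big\{\Big(\sum_{x,y}\nu(x)\nu(y)g(x,y)\Big)^{-1}:\ \nu\text{ a probability measure on }Y\Big\},
\end{equation}
with $\cp(\varnothing)=0$. It is increasing in $Y$.

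A \emph{control} is a finitely supported function $f:\Z^d\to\R$. Its squared Cameron--Martin norm is
\[
\En(f)=\frac1{2d}\sum_{\text{edges }\{x,y\}}(f(x)-f(y))^2 .
\]
The law of $\varphi+f$ has density $\exp(Z_f-\En(f)/2)$ with respect to that of $\varphi$, where $Z_f$ is a centered Gaussian variable of variance $\En(f)$. If $\Lambda$ is finite, $g_\Lambda$ is the restriction of $g$ to $\Lambda\times\Lambda$, and $z\in\R^\Lambda$, then
\begin{equation}\label{trace}
\langle z,g_\Lambda^{-1}z\rangle=\inf\{\En(f):f\text{ is a control and }f|_\Lambda=z\}.
\end{equation}

\subsection{Assumptions and known results}

Our only assumptions are that $d\ge3$ and
\[
a:=|h-h_*|>0 .
\]
In particular, we do not assume that $\theta(h_*)=0$. We use two results on \eqref{model}.

\begin{thm}[\cite{DGRS}]\label{sharp}
Let $t\ne h_*$. There are $c_t,C_t>0$ such that, for every $r\in\N$, the following holds with probability at least $1-C_t\exp(-r^{c_t})$.

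(i) If $t>h_*$, the origin is not connected to distance $r$ in $\{\varphi\ge t\}$.

(ii) If $t<h_*$, the set $\{\varphi\ge t\}\cap B(0,r)$ has a connected subset of diameter at least $r/5$, and any two of its connected subsets of diameter at least $r/10$ are connected to each other in $\{\varphi\ge t\}\cap B(0,2r)$.
\end{thm}

\begin{thm}[\cite{PS}]\label{captail}
The function $\theta$ is analytic on $\R\setminus\{h_*\}$. For $h\ne h_*$ and all $s>0$,
\[
\pr\big(|\Cl|<\infty,\ \cp(\Cl)\ge s\big)\le Ce^{-cs}.
\]
\end{thm}

It is convenient to measure levels downwards from $h_*$, so we put
\[
\Theta(u)=\theta(h_*-u),\qquad \Theta_-(u)=\Theta(u)\one_{\{u>0\}} .
\]
The function $\Theta$ is nondecreasing, zero on $(-\infty,0)$, positive on $(0,\infty)$ and smaller than $1$. It is a decreasing limit of continuous finite-volume connection probabilities. Hence it is upper semicontinuous, and thus right-continuous at $0$. The function $\Theta_-$ is left-continuous and lower semicontinuous.

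Moreover $\Theta(u)\to1$ as $u\to\infty$. Indeed, by ergodicity there is almost surely an infinite cluster at level $h_*-1$, and the origin is joined to it at all sufficiently low levels. Together with analyticity, these facts show that $\Theta$ is strictly increasing and uniformly continuous on $[0,\infty)$. We write $\omega$ for its modulus of continuity on that half-line.

\section{Variational method and main results}\label{results}

For $\xi\in\R^{\Z^d}$, let $\Cl(\xi)$ be the component of the origin in $\{\xi\ge h\}$, which is empty if $\xi_0<h$. For a real scale $N\ge1$, set
\[
\rho_N(\xi)(x)=\one_{\Cl(\xi)}(\lfloor Nx\rfloor),\qquad x\in\R^d .
\]
If the cluster is finite, then $\rho_N(\xi)\in\mathcal X$ has mass $N^{-d}|\Cl(\xi)|$. We omit the argument when $\xi=\varphi$.

On a finite set $\Lambda$ we can realize the field as $g_\Lambda^{1/2}W_1$, where $W$ is a Brownian motion in $\R^\Lambda$. The representation of Bou\'e and Dupuis \cite{BD} states that, for bounded Borel $\Phi:\R^\Lambda\to\R$,
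\begin{equation}\label{varrep}
-\log\ex\, e^{-\Phi(\varphi|_\Lambda)}=\inf_v\ex\Big[\frac12\int_0^1|v_s|^2ds+\Phi\Big(g_\Lambda^{1/2}W_1+g_\Lambda^{1/2}\int_0^1v_s\,ds\Big)\Big],
\end{equation}
where $v$ ranges over square-integrable progressively measurable processes. The next lemma reduces both large deviation bounds to statements about the controlled cluster $\Cl(\varphi+f)$. Its first part is a weak form of Gaussian isoperimetry.

\begin{lem}\label{principle}
Let $\mathsf E,\mathsf G\subset\R^{\Z^d}$ be Borel sets.

(i) Suppose that $\mathsf E$ and $\mathsf G$ depend on finitely many coordinates, and that $\xi+f\notin\mathsf E$ for every $\xi\in\mathsf G$ and every control with $\frac12\En(f)<t$, where $t>0$. Then $\pr(\varphi\in\mathsf E)\le\exp(-t\,\pr(\varphi\in\mathsf G))$.

(ii) For every control $f$ and $p>1$, we have $\pr(\varphi\in\mathsf E)\ge\pr(\varphi+f\in\mathsf E)^{p/(p-1)}e^{-p\En(f)/2}$.
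\end{lem}

\begin{proof}
(i) Apply \eqref{varrep} to $\Phi=t\one_{\mathsf E^c}$, with $\Lambda$ containing the relevant coordinates. The left-hand side is at most $-\log\pr(\varphi\in\mathsf E)$. If $\frac12\int_0^1|v_s|^2ds<t$, then by \eqref{trace} the shift in \eqref{varrep} is the restriction of a control with $\frac12\En(f)<t$. So the expression in brackets is at least $t$ whenever the uncontrolled field belongs to $\mathsf G$.

(ii) Apply H\"older's inequality to $\pr(\varphi+f\in\mathsf E)=\ex[\one_{\mathsf E}(\varphi)e^{Z_f-\En(f)/2}]$. The density has $L^p$ norm $e^{(p-1)\En(f)/2}$.
\end{proof}

The following informal picture motivates our definitions. Put $u=f+h_*-h$, so that
\[
\{\varphi+f\ge h\}=\{x:\varphi_x\ge h_*-u(x)\}.
\]
A control with energy of order $N^{d-2}$ is nearly constant on most mesoscopic boxes. In such a box we expect a giant component of density $\Theta(u)$ if $u>0$, and none if $u<0$. A finite cluster collects the giant components of some bounded components of $\{u>0\}$. Let $F=a+|u|$ on these components and $F=a-|u|$ elsewhere. Then $F$ has the same energy as $f$ and vanishes at infinity, and the cluster has density $\Theta(F-a)$. Where $F=a$, we should allow any density up to $\Theta(0)$.

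\begin{dfn}\label{viable}
A pair $(\rho,F)\in\mathcal X\times\dot H^1$ is \emph{viable} if
\[
\Theta_-(F-a)\le\rho\le\Theta(F-a)\qquad\text{almost everywhere.}
\]
The rate function is $S(\rho)=\inf\{\Di(F):(\rho,F)\text{ is viable}\}$, with $\inf\varnothing=\infty$.
\end{dfn}

Our first result makes this picture rigorous, simultaneously for all controls of bounded cost.

\begin{thm}\label{main1}
Let $M\ge1$ and $\eta>0$. There are Borel sets $\mathsf G_N$, each depending on finitely many coordinates, such that $\pr(\varphi\in\mathsf G_N)\to1$ and the following holds for all large $N$. If $\xi\in\mathsf G_N$ and $f$ is a control with
\begin{equation}\label{bounded}
\En(f)\le MN^{d-2},\qquad|\Cl(\xi+f)|<\infty,\qquad\cp(\Cl(\xi+f))\le MN^{d-2},
\end{equation}
then there is a viable pair $(\rho,F)$ such that
\[
\|\rho_N(\xi+f)-\rho\|_*\le\eta,\qquad \Di(F)\le\tfrac12N^{2-d}\En(f)+\eta .
\]
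\end{thm}

The LDP reads as follows.

\begin{thm}\label{main2}
Let $d\ge3$ and $h\ne h_*$. For all $s,\eta>0$ and $\rho\in\mathcal X$,
\begin{align}
\limsup_{N\to\infty}N^{2-d}\log\pr\big(|\Cl|<\infty,\ \dist(\rho_N,\{S\le s\})\ge\eta\big)&\le-s,\label{upper}\\
\liminf_{N\to\infty}N^{2-d}\log\pr\big(|\Cl|<\infty,\ \|\rho_N-\rho\|_*<\eta\big)&\ge-S(\rho).\label{lower}
\end{align}
The sublevel sets $\{S\le s\}$ are compact in the weak-$*$ topology of $L^\infty$.
\end{thm}

\begin{rem}
This is the Freidlin--Wentzell formulation of the LDP. It implies the usual bounds for weak-$*$ open and closed sets. We need the stronger statement because the total mass is continuous for $\|\cdot\|_*$ but not for the weak-$*$ topology. The sublevel sets are translation invariant, so for $s>0$ they are not compact for $\|\cdot\|_*$.
\end{rem}

The least cost of unit mass and the set of optimal densities are
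\begin{equation}\label{Jdef}
J(a)=\inf\Big\{\Di(F):F\in\dot H^1,\ \int\Theta(F-a)\ge1\Big\},\qquad
\mathscr W=\Big\{\rho\in\mathcal X:\int\rho=1,\ S(\rho)=J(a)\Big\}.
\end{equation}

\begin{thm}\label{main3}
Let $d\ge3$ and $h\ne h_*$.

(i) The number $J(a)$ lies in $(0,\infty)$, it equals the minimum in \eqref{headline}, and
\[
\lim_{n\to\infty}n^{-\gamma}\log\pr(n\le|\Cl|<\infty)=-J(a).
\]

(ii) The set $\mathscr W$ is not empty. Each of its elements is a translate of a radial nonincreasing function that is positive on a Euclidean ball and zero outside it. For every $\eta>0$ there is $c_\eta>0$ such that, for large $n$ and $N=n^{1/d}$,
\[
\pr\big(\dist(\rho_N,\mathscr W)\ge\eta\ \big|\ n\le|\Cl|<\infty\big)\le\exp(-c_\eta n^\gamma).
\]
\end{thm}

\begin{cor}\label{largest}
Let $h\ne h_*$, and let $V_R$ be the largest cardinality of a finite component of $\{\varphi\ge h\}$ that meets $B(0,R)$. As $R\to\infty$,
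\[
\frac{V_R}{(\log R)^{d/(d-2)}}\longrightarrow\Big(\frac d{J(a)}\Big)^{d/(d-2)}\qquad\text{in probability.}
\]
\end{cor}

The three theorems are proved in Sections \ref{limit}, \ref{ldp} and \ref{compare}, and the corollary in Appendix \ref{app}.

\section{A priori estimates for the controlled cluster}\label{tight}

We work with two intermediate scales,
\[
L=\lfloor N^{1/(2d)}\rfloor,\qquad\ell=\lfloor L^{1/6}\rfloor .
\]
A \emph{box} is a set $Q=Lz+[0,L)^d$ with $z\in\Z^d$, viewed in $\R^d$ or in $\Z^d$ according to context. We write $Q^{(1)}$ and $Q^{(2)}$ for the concentric cubes of sides $3L$ and $5L$. The boxes contained in $Q^{(1)}$ are the \emph{neighbors} of $Q$. Given $\delta>0$ and a control $f$, we call $Q$ \emph{calm} if the oscillation of $f$ over the sites of $Q^{(2)}$ is at most $\delta$.

This section shows that the boxes that are not calm, and the sparse part of the cluster, are negligible.

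\begin{prop}\label{apriori}
Let $\delta>0$, and suppose that $\xi$ and $f$ satisfy \eqref{bounded}.

(i) After rescaling by $1/N$, the total volume and the total boundary area of the boxes that are not calm are at most $C_M\delta^{-2}N^{-1/2}$.

(ii) For $\varepsilon>0$, the boxes that contain at most $\varepsilon L^d$ sites of $\Cl(\xi+f)$ together contain at most $C_M(\varepsilon+L^2N^{-2})N^d$ of its sites. In particular, $|\Cl(\xi+f)|\le C_MN^d$.
\end{prop}

The second part relies on the fact that a sparse set has large capacity.

\begin{lem}\label{sparse}
Let $Y\subset\Z^d$ be finite, with $|Y\cap Q|\le\varepsilon L^d$ for every box $Q$. Then
\[
|Y|\le C\big(L^2\cp(Y)+\varepsilon\cp(Y)^{1/\gamma}\big).
\]
\end{lem}

\begin{proof}
Let $b:\R^d\to[0,\varepsilon]$ be equal to $L^{-d}|Y\cap Q|$ on each box $Q$, and fix $x\in Y$. The neighbors of the box of $x$ contribute at most $CL^2$ to $\sum_{y\in Y}g(x,y)$. On every other box, $|x-y|$ varies by at most a constant factor. Hence
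\[
\sum_{y\in Y}g(x,y)\le CL^2+C\int b(y)|x-y|^{2-d}dy\le CL^2+C\varepsilon^\gamma|Y|^{1-\gamma}.
\]
For the last inequality, note that $\int b=|Y|$, so the integral is largest when $b=\varepsilon$ on a ball of volume $|Y|/\varepsilon$ centered at $x$. The uniform measure in \eqref{capdef} now gives $|Y|\le C\cp(Y)(L^2+\varepsilon^\gamma|Y|^{1-\gamma})$. One of the two terms on the right is at least $|Y|/2$, and the claim follows in either case.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
(i) Any two sites of $Q^{(2)}$ are joined inside it by a path of at most $5dL$ edges. By the Cauchy--Schwarz inequality, if $Q$ is not calm then the edges of $Q^{(2)}$ contribute at least $c\delta^2/L$ to $\En(f)$. Each edge lies in at most $5^d$ such cubes, so at most $CM\delta^{-2}LN^{d-2}$ boxes are not calm. Each has rescaled volume and boundary area at most $2d(L/N)^{d-1}$. The claim follows since $L^d\le N^{1/2}$.

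(ii) Apply Lemma \ref{sparse} to the part of the cluster lying in these boxes, whose capacity is at most $MN^{d-2}$. The last assertion is the case $\varepsilon=1$.
\end{proof}

\section{Limiting behavior of the controlled cluster}\label{limit}

In this section we prove Theorem \ref{main1}. We first describe a typical sample of the field (Lemma \ref{good}). We then find the density of the controlled cluster in a calm box (Lemma \ref{local}) and construct the profile $F$ by reflection (Lemma \ref{reflect}).

Fix $\delta\in(0,a/6]$. Choose $K\in\delta\N$ with $K\ge a$ and $\Theta(K)\ge1-\delta$, and put
\[
\varepsilon=\omega(5\delta)+2\delta .
\]
Given $\xi$ and $t\in\R$, let $\Arm(t)$ be the set of sites $x$ that are joined to distance $\ell$ from $x$ by a path in $\{\xi\ge h_*-t\}$. This set increases with $t$. A box is \emph{in range} if its sites belong to $B(0,N^{d+1})$. Let $\mathsf G_N$ be the set of $\xi$ such that, for every box $Q$ in range and every $t\in\{\delta,2\delta,\dots,K\}$:
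\begin{itemize}
\item[(G1)] $\Arm(-\delta)\cap Q=\varnothing$;
\item[(G2)] $\Arm(t)\cap Q$ is not empty, and $\big|L^{-d}|\Arm(t)\cap Q|-\Theta(t)\big|\le\delta$;
\item[(G3)] all sites of $\Arm(t)\cap Q^{(1)}$ are connected to each other in $\{\xi\ge h_*-t\}\cap Q^{(2)}$.
\end{itemize}
The set $\mathsf G_N$ depends on finitely many coordinates. The next lemma is proved in Appendix \ref{app}.

\begin{lem}\label{good}
For fixed $\delta$, we have $\pr(\varphi\in\mathsf G_N)\to1$ as $N\to\infty$.
\end{lem}

Now let $\xi\in\mathsf G_N$, let $f$ be any control, and set $u=f+h_*-h$. For a calm box $Q$, let $u_Q$ be the largest element of $\delta\Z$ not exceeding the minimum of $u$ over the sites of $Q^{(2)}$. Thus
\begin{equation}\label{uQ}
u_Q\le u\le u_Q+2\delta\qquad\text{at all sites of }Q^{(2)}.
\end{equation}
A calm box in range is called \emph{subcritical} if $u_Q\le-3\delta$, \emph{critical} if $-2\delta\le u_Q\le0$, and \emph{supercritical} if $u_Q\ge\delta$. The \emph{core} of a supercritical box is $\Arm(u_Q\wedge K)\cap Q$. A supercritical box is \emph{filled} if its core is contained in $\Cl(\xi+f)$. For every box we write $\bar\rho_Q=L^{-d}|\Cl(\xi+f)\cap Q|$, and we set $\bar\rho(x)=\bar\rho_Q$ when $Nx\in Q$.

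\begin{lem}\label{local}
(i) The core of a supercritical box lies in a single component of $\{\xi+f\ge h\}$. Neighboring supercritical boxes have their cores in the same component.

(ii) Suppose that $\Cl(\xi+f)$ has diameter at least $2\ell$, possibly infinite. Then
\[
\begin{array}{ll}
\bar\rho_Q=0&\text{if $Q$ is subcritical,}\\[2pt]
\bar\rho_Q\le\Theta(0)+\varepsilon&\text{if $Q$ is critical,}\\[2pt]
\bar\rho_Q\le\varepsilon&\text{if $Q$ is supercritical and not filled,}\\[2pt]
|\bar\rho_Q-\Theta(u_Q\wedge K)|\le\varepsilon&\text{if $Q$ is filled.}
\end{array}
\]
\end{lem}

\begin{proof}
(i) Let $Q$ be supercritical and $t=u_Q\wedge K$. By \eqref{uQ}, $\{\xi\ge h_*-t\}\cap Q^{(2)}\subset\{\xi+f\ge h\}$. By (G3), the set $\Arm(t)\cap Q^{(1)}$ therefore lies in one component of $\{\xi+f\ge h\}$. It contains the core of $Q$. If $Q'$ is a supercritical neighbor, it also contains $\Arm(\delta)\cap Q'$, which is a nonempty subset of the core of $Q'$.

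(ii) Each site $x\in\Cl(\xi+f)\cap Q$ is joined to distance $\ell$ by a path in $\Cl(\xi+f)\cap B(x,\ell)$. By \eqref{uQ},
\begin{equation}\label{inclusion}
\Cl(\xi+f)\cap Q\subset\Arm(u_Q+2\delta)\cap Q .
\end{equation}
The first two claims follow from (G1) and from (G2) with $t=2\delta$.

Let $Q$ be supercritical and $t=u_Q\wedge K$. The right-hand side of \eqref{inclusion} has density at most $\Theta(t+2\delta)+\delta$ in $Q$. This is (G2) if $u_Q+2\delta\le K$, and otherwise the bound is at least $1$. The same set contains the core, whose density is at least $\Theta(t)-\delta$. By (i), the cluster either contains the core or is disjoint from it. The last two claims follow.
\end{proof}

For the rest of this section assume \eqref{bounded}. Terms $o(1)$ tend to zero as $N\to\infty$ for fixed $M$ and $\delta$, uniformly in $\xi$ and $f$. By Proposition \ref{apriori}(ii), when $N$ is large every box that meets the cluster is in range, and so are its neighbors.

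Extend $u$ to $\R^d$ by multilinear interpolation on unit cubes, and set $U(x)=u(Nx)$. On a unit cube, each partial derivative of $u$ is a convex combination of the increments along $2^{d-1}$ parallel edges. Each weight has integral $2^{1-d}$, and each edge belongs to $2^{d-1}$ cubes. Jensen's inequality therefore gives
\begin{equation}\label{interp}
\Di(U)\le\tfrac12N^{2-d}\En(f).
\end{equation}
The bounds \eqref{uQ} remain valid for the extension on the closure of a calm box $Q$.

Let $V$ be the union of the filled boxes, rescaled by $1/N$. It is bounded, since each filled box meets the cluster. Define the reflected control
\begin{equation}\label{Gdef}
G=a-2\delta+(2\cdot\one_V-1)\,T(U),\qquad T(s)=(|s|-2\delta)_+\wedge K .
\end{equation}
Outside a compact set we have $|U|=a$, so $G$ has compact support.

\begin{lem}\label{reflect}
There is $\widetilde G\in C_c^\infty(\R^d)$ such that $\Di(\widetilde G)\le\frac12N^{2-d}\En(f)+o(1)$ and $|\{|G-\widetilde G|>\delta\}|=o(1)$.
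\end{lem}

\begin{proof}
The function $T(U)$ is Lipschitz and $V$ is a finite union of cubes. The distributional gradient of $G$ is thus
\[
DG=X\,dx+\nu,\qquad X=(2\cdot\one_V-1)\nabla T(U),\qquad\nu=2\,T(U)\,D\one_V,
\]
and $|X|\le|\nabla U|$.

Consider a face shared by a filled box $Q$ and a calm box $Q'$ that is not filled. By Lemma \ref{local}(i), $Q'$ is not supercritical, so $u_{Q'}\le0$. By \eqref{uQ} for both boxes, $\delta\le u\le2\delta$ on that face, and $T(u)$ vanishes there. Hence $\nu$ is carried by the rescaled faces of boxes that are not calm. By Proposition \ref{apriori}(i), its total variation satisfies $\|\nu\|\le C_{M,\delta}N^{-1/2}$.

Let $\chi_r$ be a standard mollifier supported in the ball of radius $r=N^{-1/(2d)}$, and set $\widetilde G=G*\chi_r$. Then
\[
\|\nabla\widetilde G\|_2\le\|X\|_2+\|\nu\|\,\|\chi_r\|_2\le\|\nabla U\|_2+C_{M,\delta}N^{-1/4}.
\]
With \eqref{interp}, this proves the first claim.

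By the fundamental theorem of calculus, $G-\widetilde G=k_r*DG$, where $k_r(z)=\int_0^1t^{-d-1}z\,\chi_r(z/t)\,dt$ satisfies $\|k_r\|_1\le r$. So $G-\widetilde G$ is the sum of a function with $L^2$ norm at most $r\|X\|_2$ and a function with $L^1$ norm at most $r\|\nu\|$. Chebyshev's inequality gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
If the cluster has diameter less than $2\ell$, its rescaled mass is $o(1)$ and the viable pair $(0,0)$ will do. Otherwise Lemma \ref{local}(ii) applies. Define
\[
F=\begin{cases}\frac a{a-3\delta}\,\widetilde G&\text{if }\widetilde G<a-3\delta,\\ a&\text{if }a-3\delta\le\widetilde G\le a,\\ \widetilde G&\text{if }\widetilde G>a,\end{cases}
\qquad
\rho=\begin{cases}\Theta(F-a)&\text{if }F\ne a,\\ \bar\rho\wedge\Theta(0)&\text{if }F=a.\end{cases}
\]
The pair $(\rho,F)$ is viable, and Lemma \ref{reflect} gives
\begin{equation}\label{Fenergy}
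\Di(F)\le\Big(\frac a{a-3\delta}\Big)^2\Big(\tfrac12N^{2-d}\En(f)+o(1)\Big).
\end{equation}
For large $N$ we thus have $\Di(F)\le4M$, and $|\{F\ge a\}|\le C_M$ by \eqref{sobolev}.

Let $Z$ be the union of $\{|G-\widetilde G|>\delta\}$ and the rescaled boxes that are not calm. Then $|Z|=o(1)$. Take $x\notin Z$, and let $Q$ be the box containing $Nx$. There are three cases, in which we recall that $\bar\rho_Q=0$ for boxes out of range.

\emph{Case 1: $Q$ is filled.} Let $t=u_Q\wedge K$. By \eqref{uQ} and \eqref{Gdef}, $G(x)-a$ lies in $[t-4\delta,t-2\delta]$ and is at least $-2\delta$. Hence $\widetilde G(x)\ge a-3\delta$, and $F(x)-a=(\widetilde G(x)-a)_+$ is within $5\delta$ of $t$. Lemma \ref{local} gives $|\bar\rho(x)-\Theta(F(x)-a)|\le2\varepsilon$. Therefore $|\bar\rho(x)-\rho(x)|\le2\varepsilon$, whether or not $F(x)=a$.

\emph{Case 2: $Q$ is not filled and $F(x)\ge a$.} Here $G(x)\le a-2\delta$, so $F(x)=a$. Lemma \ref{local} gives $\bar\rho(x)\le\Theta(0)+\varepsilon$, and so $|\bar\rho(x)-\rho(x)|\le\varepsilon$.

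\emph{Case 3: $Q$ is not filled and $F(x)<a$.} Here $\rho(x)=0$ and $G(x)<a-2\delta$. Thus $|U(x)|>2\delta$, and $Q$ is not critical. Lemma \ref{local} gives $\bar\rho_Q\le\varepsilon$. By Proposition \ref{apriori}(ii), the integral of $\bar\rho$ over all such points is at most $C_M\varepsilon+o(1)$.

The first two cases occur inside $\{F\ge a\}$. Hence $\|\bar\rho-\rho\|_1\le C_M\varepsilon+o(1)$, with $C_M$ independent of $\delta$. By \eqref{grid}, $\|\rho_N(\xi+f)-\bar\rho\|_*\le C_ML/N$. In view of \eqref{Fenergy} and Lemma \ref{good}, the theorem follows by choosing $\delta$ small in terms of $M$ and $\eta$, and then $N$ large.
\end{proof}

\section{Proof of the Large Deviation Principle}\label{ldp}

We now prove Theorem \ref{main2}. The upper bound follows quickly from Theorem \ref{main1}. We then show that the sublevel sets are compact and that every viable pair can be approximated by regular ones. For those we construct nearly optimal controls.

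\subsection{The upper bound}

Fix $s,\eta>0$ and $0<\eta'<\eta\wedge s$. By Theorem \ref{captail} we can choose $M\ge1\vee2s$ such that
\[
\pr\big(|\Cl|<\infty,\ \cp(\Cl)>MN^{d-2}\big)\le Ce^{-sN^{d-2}}.
\]
Let $\mathsf E$ be the set of $\xi$ for which $\Cl(\xi)$ is finite, $\cp(\Cl(\xi))\le MN^{d-2}$ and $\dist(\rho_N(\xi),\{S\le s\})\ge\eta$. By Lemma \ref{sparse} only finitely many clusters are possible, so $\mathsf E$ depends on finitely many coordinates.

Take $\mathsf G_N$ from Theorem \ref{main1} with parameters $M$ and $\eta'$, and let $N$ be large. Suppose that $\xi\in\mathsf G_N$, that $\frac12\En(f)<(s-\eta')N^{d-2}$ and that $\xi+f\in\mathsf E$. Then \eqref{bounded} holds, and the theorem places $\rho_N(\xi+f)$ within $\eta'$ of $\{S\le s\}$. This contradicts the definition of $\mathsf E$. Lemma \ref{principle}(i) therefore gives
\[
\pr(\varphi\in\mathsf E)\le\exp\big(-(s-\eta')N^{d-2}\,\pr(\varphi\in\mathsf G_N)\big).
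\]
Letting $N\to\infty$ and then $\eta'\to0$ proves \eqref{upper}.

\subsection{Compactness of sublevel sets and regular profiles}

\begin{lem}\label{closed}
Let $(\rho_k,F_k)$ be viable, with $\sup_k\Di(F_k)<\infty$. Along a subsequence, $\rho_k\to\rho$ weakly-$*$ and $F_k\to F$ weakly in $\dot H^1$ and almost everywhere, where $(\rho,F)$ is viable. Consequently, the infimum defining $S(\rho)$ is attained when it is finite, and the sublevel sets of $S$ are weak-$*$ compact.
\end{lem}

\begin{proof}
Both sequences are bounded, so such a subsequence exists. Let $0\le\psi\in C_c(\R^d)$. Since $\Theta$ is upper and $\Theta_-$ is lower semicontinuous, Fatou's lemma gives
\[
\int\psi\,\Theta_-(F-a)\le\int\psi\rho\le\int\psi\,\Theta(F-a).
\]
In particular $\rho\le\one_{\{F\ge a\}}$ is integrable, and the pair is viable. The last assertions follow from the weak lower semicontinuity of $\Di$.
\end{proof}

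Call $F$ \emph{regular} if it is Lipschitz and compactly supported, and if the open set $\{F>a\}$ is connected and contains the origin.

\begin{lem}\label{dense}
For every viable pair $(\rho,F)$ there are regular $F_k$ such that $\limsup_k\Di(F_k)\le\Di(F)$ and $\|\Theta_-(F_k-a)-\rho\|_*\to0$.
\end{lem}

\begin{proof}
\emph{Step 1: smoothing.} Let $\eta>0$ and $P=\{F=a\}$. This set has finite measure, and $0\le\rho\le\Theta(0)$ on it. Choosing a subset of $P$ of suitable measure in each cube of a fine grid, we obtain from \eqref{grid} a set $E\subset P$ with $\|\rho\one_P-\Theta(0)\one_E\|_*\le\eta$. Approximating $\one_E-\one_{P\setminus E}$ in $L^1$, we find $\psi\in C_c^\infty$ that is positive on $E$ and negative on $P\setminus E$, apart from a set of measure at most $\eta$.

Choose $F_k\in C_c^\infty$ within $k^{-2}$ of $F+\psi/k$ in $\dot H^1$. Then $F_k\to F$ in $\dot H^1$ and in $L^{2/\gamma}$. The function $\Theta_-$ is continuous away from $0$, and $\Theta_-(F_k-a)\le|F_k/a|^{2/\gamma}$. By dominated convergence along subsequences, $\Theta_-(F_k-a)\to\rho$ in $L^1(\R^d\setminus P)$.

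On $P$ we have $k(F_k-a)\to\psi$ in measure. Since $\Theta$ is right-continuous at $0$, it follows that $\Theta_-(F_k-a)\to\Theta(0)\one_{\{\psi>0\}}$ in measure on $P\cap\{\psi\ne0\}$. Hence $\limsup_k\|\Theta_-(F_k-a)-\rho\|_*\le2\eta$. We may therefore assume that $F\in C_c^\infty$ and $\rho=\Theta_-(F-a)$.

\emph{Step 2: connecting the components.} By Sard's theorem there are numbers $t\uparrow1$ for which $a$ is a regular value of $tF$. By left-continuity, $\Theta_-(tF-a)\to\Theta_-(F-a)$ in $L^1$. So we may also assume that $\{F>a\}$ has finitely many components.

Let $\Gamma$ consist of the origin and of one segment from the origin to a point of each component, and let $r(x)$ be the Euclidean distance to $\Gamma$. Put
\[
\zeta_k=1\wedge\frac{(-\log(kr))_+}{\log k},\qquad F_k=F\vee(2a\zeta_k),\qquad k\ge2 .
\]
Since $d\ge3$, we have $|\{r<s\}|\le C_\Gamma s^2$ for $s\le1$. Summing over dyadic shells between $k^{-2}$ and $k^{-1}$ gives $\Di(\zeta_k)\le C_\Gamma/\log k$. Hence $\Di(F_k)\le\Di(F)+o(1)$.

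The set $\{F_k>a\}$ is the union of $\{F>a\}$ and a connected neighborhood of $\Gamma$, so $F_k$ is regular. Finally, $\Theta_-(F_k-a)$ and $\Theta_-(F-a)$ agree outside $\{r<1/k\}$, whose measure tends to zero.
\end{proof}

\subsection{The lower bound}

By Lemma \ref{dense}, it suffices to prove \eqref{lower} for $\rho=\Theta_-(F-a)$ with $F$ regular, and with $\Di(F)$ in place of $S(\rho)$. Write $O=\{F>a\}$. For $\kappa\in(0,1)$ define
\begin{equation}\label{optcontrol}
\Phi=\begin{cases}(1-\kappa)F&\text{if }h>h_*,\\ (1+\kappa)\big(|F-a|-a\big)&\text{if }h<h_*,\end{cases}
\qquad f_N(x)=\int_{[0,1]^d}\Phi\Big(\frac{x+y}N\Big)dy .
\end{equation}
The function $\Phi$ is Lipschitz with compact support, so $f_N$ is a control. Jensen's inequality gives
\begin{equation}\label{cost}
\tfrac12\En(f_N)\le\Di(\Phi)N^{d-2}\le(1+\kappa)^2\Di(F)N^{d-2}.
\end{equation}
In both cases, $U=\Phi+h_*-h$ satisfies
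\[
U=-\kappa a\ \text{ on }\partial O,\qquad|U-(F-a)|\le\kappa\|F\|_\infty\ \text{ on }O .
\]

Choose a connected open set $O'\ni0$ with closure in $O$ and $|O\setminus O'|<\eta/2$. Take $\kappa$ small enough that $U>0$ on the closure of $O'$. Then take $\delta\le a/6$ small enough that $U\ge3\delta$ on $O'$ and $5\delta\le\kappa a$. We use the notation of Lemma \ref{local} with this $\delta$ and with $f=f_N$. For large $N$ all boxes are calm, and $|u_Q-U(x)|\le2\delta$ whenever $Nx\in Q^{(1)}$. Thus every box that meets $NO'$ is supercritical, and every box for which $Q^{(1)}$ meets $N\partial O$ is subcritical.

Consider the event that $\varphi\in\mathsf G_N$ and $0\in\Arm(\delta)$. By Lemma \ref{good}, its probability is at least $\Theta(\delta)-o(1)$. On this event the origin belongs to the core of its box. Since $O'$ is connected, Lemma \ref{local}(i) shows that all boxes meeting $NO'$ are filled. In particular, $\Cl(\varphi+f_N)$ has diameter at least $2\ell$.

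Along any path from the origin, the first box not contained in $NO$ is subcritical. By Lemma \ref{local}(ii) the cluster does not reach such a box. It is therefore finite, and $\bar\rho=0$ outside $O$. The estimate for filled boxes, together with $|\Theta(u_Q\wedge K)-\Theta(u_Q)|\le\delta$, now gives
\[
\|\bar\rho-\rho\|_1\le|O\setminus O'|+|O|\big(\varepsilon+\delta+\omega(2\delta+\kappa\|F\|_\infty)\big).
\]
For small $\kappa$ and $\delta$ this is less than $3\eta/4$. By \eqref{grid}, for large $N$,
\[
\pr\big(|\Cl(\varphi+f_N)|<\infty,\ \|\rho_N(\varphi+f_N)-\rho\|_*<\eta\big)\ge\Theta(\delta)/2>0 .
\]
By Lemma \ref{principle}(ii) and \eqref{cost}, the left-hand side of \eqref{lower} is at least $-p(1+\kappa)^2\Di(F)$. Letting $p\downarrow1$ and $\kappa\downarrow0$ completes the proof of Theorem \ref{main2}.

\section{The volume tail and comparison to independent percolation}\label{compare}

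In supercritical independent percolation, a large finite cluster has constant density in the region it occupies. Its cost is an anisotropic perimeter of that region, minimized by the Wulff crystal \cite{Cerf2}. We now identify the corresponding objects for the free field.

\subsection{An explicit form of the rate function}

For a measurable $E\subset\R^d$ and $\rho\in\mathcal X$, let
\[
\Cp(E)=\inf\Big\{\int|\nabla H|^2:H\in\dot H^1,\ H\ge1\text{ a.e.\ on }E\Big\},\qquad
w_\rho(x)=\inf\{t\ge0:\Theta(t)\ge\rho(x)\}.
\]

\begin{prop}\label{explicit}
If $w_\rho\in\dot H^1$, then
\begin{equation}\label{Sexplicit}
S(\rho)=\frac1{4d}\Big((h-h_*)^2\,\Cp(\{\rho>0\})+\int|\nabla w_\rho|^2\Big).
\end{equation}
Otherwise $S(\rho)=\infty$.
\end{prop}

\begin{proof}
Since $\Theta$ is continuous and strictly increasing on $[0,\infty)$, a pair $(\rho,F)$ is viable if and only if $(F-a)_+=w_\rho$ a.e.\ and $F\ge a$ a.e.\ on $\{\rho>0\}$. For such a pair, $w_\rho\in\dot H^1$ and $\Di(F)=\Di(F\wedge a)+\Di(w_\rho)$. This gives the lower bound on $S(\rho)$.

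Conversely, let $w_\rho\in\dot H^1$ and let $H$ be admissible for $\Cp(\{\rho>0\})$. Since $\{w_\rho>0\}\subset\{\rho>0\}$, the function $F=a(H\wedge1)+w_\rho$ forms a viable pair with $\rho$. At almost every point, one of its two summands has zero gradient. Hence $\Di(F)\le a^2\Di(H)+\Di(w_\rho)$.
\end{proof}

\begin{rem}
The first term in \eqref{Sexplicit} replaces the perimeter. For $h<h_*$ it is the cost of a hole found in \cite{Sz19}. The second term is the cost of making the interior percolate, and it does not depend on $h$. The symmetry of $S$ about $h_*$ agrees with the radius asymptotics of \cite{GRS} in $d=3$. On the metric graph, where the critical level is zero, bounded clusters at opposite levels have exactly the same law \cite{DPR2}. Here the symmetry emerges at the macroscopic scale, from the two different controls in \eqref{optcontrol}.
\end{rem}

\subsection{Optimal densities}

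Replacing $F$ by $F(\cdot/\lambda)$ multiplies $\Di(F)$ by $\lambda^{d-2}$ and $\int\Theta(F-a)$ by $\lambda^d$. Hence $J(a)<\infty$ and
\begin{equation}\label{iso}
\Di(F)\ge J(a)\Big(\int\Theta(F-a)\Big)^\gamma,\qquad S(\rho)\ge J(a)\Big(\int\rho\Big)^\gamma .
\end{equation}
By \eqref{sobolev}, $J(a)>0$. If $0<a'<a$ and $F$ is admissible for $J(a')$, then $(a/a')F$ is admissible for $J(a)$. Therefore
\begin{equation}\label{Jcont}
J(a')\le J(a)\le(a/a')^2J(a').
\end{equation}

The next lemma is a concentration-compactness argument in the manner of Lions \cite{Lions}.

\begin{lem}\label{stable}
Suppose that $\limsup_kS(\rho_k)\le J(a)$ and $\liminf_k\int\rho_k\ge1$. After translations, a subsequence of $(\rho_k)$ converges for $\|\cdot\|_*$ to an element of $\mathscr W$. In particular, $\mathscr W\ne\varnothing$.
\end{lem}

\begin{proof}
By \eqref{iso}, $\int\rho_k\to1$ and $S(\rho_k)\to J(a)$. Choose viable pairs $(\rho_k,F_k)$ with $\Di(F_k)=S(\rho_k)$. The functions $(F_k-a/2)_+$ are bounded in $H^1(\R^d)$ by \eqref{sobolev}, and they are at least $a/2$ on sets of measure at least $\int\rho_k$. Lieb's translation lemma \cite[Theorem 8.10]{LL} says that such a sequence has, after translations, a subsequence with a nonzero weak limit. By Lemma \ref{closed}, we may thus assume that $(\rho_k,F_k)$ converges to a viable pair $(\rho,F)$ with $F\ne0$. Let $m=\int\rho\in[0,1]$.

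Fix $\delta\in(0,a)$. The set $\{F>\delta\}$ has finite measure, so the mass of $\rho_k$ on it has a limit that is at most $m$. On its complement, $\rho_k\le\Theta(F_k-F-(a-\delta))$. By \eqref{iso} with $a-\delta$ in place of $a$,
\[
\liminf_k\Di(F_k-F)\ge J(a-\delta)(1-m)^\gamma .
\]
Weak convergence gives $\Di(F_k)=\Di(F)+\Di(F_k-F)+o(1)$. Letting $\delta\to0$ and using \eqref{Jcont} and \eqref{iso}, we obtain
\[
J(a)\ge\Di(F)+J(a)(1-m)^\gamma\ge J(a)\big(m^\gamma+(1-m)^\gamma\big).
\]
The first inequality excludes $m=0$, because $F\ne0$. Since $\gamma<1$, the chain also excludes $0<m<1$. So $m=1$ and $S(\rho)=J(a)$. As the masses converge, $\|\rho_k-\rho\|_*\to0$.

For the last assertion, take $\rho_k=\Theta(F_k-a)$ along a minimizing sequence for $J(a)$.
\end{proof}

Let $F^*$ denote the symmetric decreasing rearrangement of a nonnegative $F\in\dot H^1$. The P\'olya--Szeg\H{o} inequality states that $\Di(F^*)\le\Di(F)$. If equality holds and the set $\{\nabla F^*=0\}\cap\{0<F^*<\operatorname{ess\,sup}F^*\}$ is null, then $F$ is a translate of $F^*$. This is the theorem of Brothers and Ziemer \cite{BZ}; see also \cite{BF}.

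\begin{lem}\label{ball}
Every $\rho\in\mathscr W$ has the form described in Theorem \ref{main3}(ii). Moreover, $J(a)$ equals the minimum in \eqref{headline}.
\end{lem}

\begin{proof}
Let $(\rho,F)$ be viable with $\Di(F)=J(a)$. By \eqref{iso}, $\int\Theta(F-a)\le1=\int\rho$. Hence $\rho=\Theta(F-a)$, and $F$ is a minimizer in \eqref{Jdef}. Since $F_+$ is also admissible, $F\ge0$. The rearrangement $F^*=\phi(|x|)$ is admissible too, so it is a minimizer and $\Di(F^*)=\Di(F)$.

Adding a nonnegative test function to $F^*$ preserves admissibility, so $-\Delta F^*\ge0$. Thus $-r^{d-1}\phi'(r)$ agrees almost everywhere with a nonnegative nondecreasing function. It follows that there is $r_0\ge0$ such that $\phi$ is constant on $(0,r_0)$ and $\phi'<0$ almost everywhere on $(r_0,\infty)$. By the Brothers--Ziemer theorem, $F$ is a translate of $F^*$.

The set $\{F\ge a\}$ is therefore a ball, outside which $\rho=0$. Either $F>a$ throughout its interior, or $F=a$ on the whole ball. In the second case $\int\rho=1$ forces $\Theta(0)>0$. In both cases $\rho$ is positive, radial and nonincreasing on the ball.

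Now let $0\le w\in H^1_0(\B)$. The function $w+a(1\wedge|x|^{2-d})$ has Dirichlet integral $(d-2)\sigma_da^2+\int|\nabla w|^2$ and mass $\int_\B\Theta(w)$. By \eqref{iso}, the quotient in \eqref{headline} is at least $J(a)$. Conversely, translate and dilate the minimizer $F$ so that $\{F\ge a\}$ becomes the unit ball, and take $w=(F-a)_+$. Since $\Cp(\B)=(d-2)\sigma_d$, the quotient for this $w$ is at most $\Di(F)/(\int\Theta(F-a))^\gamma=J(a)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Take $N=n^{1/d}$. Then $N^{d-2}=n^\gamma$, and $|\Cl|\ge n$ means $\int\rho_N\ge1$.

(i) Let $0<s<J(a)$. By \eqref{iso}, all elements of $\{S\le s\}$ have mass at most $(s/J(a))^{1/\gamma}<1$. So \eqref{upper} gives $\limsup_n n^{-\gamma}\log\pr(n\le|\Cl|<\infty)\le-s$. In the other direction, let $\rho\in\mathscr W$ and $\lambda>1$. The density $\rho(\cdot/\lambda)$ has mass $\lambda^d>1$ and rate $\lambda^{d-2}J(a)$. By \eqref{lower}, the lower limit is at least $-\lambda^{d-2}J(a)$. Let $s\uparrow J(a)$ and $\lambda\downarrow1$. The formula for $J(a)$ is in Lemma \ref{ball}.

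(ii) The description of $\mathscr W$ is contained in Lemmas \ref{stable} and \ref{ball}. Since $\mathscr W$ is translation invariant, Lemma \ref{stable} provides $\eta'\in(0,\eta/2)$ such that
\[
S(\rho)\le J(a)+\eta'\ \text{ and }\ \int\rho\ge1-\eta'\quad\Longrightarrow\quad\dist(\rho,\mathscr W)<\eta/2 .
\]
If $\int\rho_N\ge1$ and $\dist(\rho_N,\mathscr W)\ge\eta$, then $\rho_N$ is at distance at least $\eta'$ from $\{S\le J(a)+\eta'\}$. By \eqref{upper} and (i), the conditional probability of this event is at most $\exp(-(\eta'-o(1))n^\gamma)$.
\end{proof}

\subsection{Behavior as $h\to h_*$}

The order of magnitude of $J$ can be read directly from the percolation probability.

\begin{prop}\label{near}
Let $j(a)=\inf_{t>0}(a+t)^2\,\theta(h_*-t)^{-\gamma}$. There are $c,C>0$, depending only on $d$, such that $c\,j(a)\le J(a)\le C\,j(a)$ for all $a>0$.
\end{prop}

\begin{proof}
The definition of $j$ and the right-continuity of $\Theta$ give $\Theta(F-a)\le(F^2/j(a))^{1/\gamma}$. If $F$ is admissible in \eqref{Jdef}, integration and \eqref{sobolev} yield $j(a)\le\|F\|_{2/\gamma}^2\le C\Di(F)$. For the upper bound, apply \eqref{iso} to $F=(a+t)(1\wedge|x|^{2-d})$, whose mass is at least $|\B|\Theta(t)$.
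\end{proof}

\begin{rem}
Suppose that $\theta(h_*-t)=t^{\beta+o(1)}$ as $t\downarrow0$, for some $\beta<2/\gamma$. Then Proposition \ref{near} gives $J(a)=a^{2-\beta\gamma+o(1)}$ as $a\downarrow0$. We make no claim about the existence or the value of $\beta$.
\end{rem}

\section{Conclusions, extensions and future work}\label{conc}

We have determined the logarithmic asymptotics of the volume of a finite cluster in \eqref{model} at every non-critical level, and shown that a large finite cluster is round. Both results come from an LDP with the rate function \eqref{Sexplicit}.

Several questions remain open. We have not shown that the optimal density is unique up to translation, so Theorem \ref{main3}(ii) allows more than one radius. We have not treated the point probabilities $\pr(|\Cl|=n)$, for which Theorem \ref{main3} gives only the upper bound. The critical level is also excluded, since Theorem \ref{captail} does not apply there.

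It would be natural to treat other long-range dependent Gaussian fields. Lemma \ref{principle} holds for any Gaussian field, but the reflection \eqref{Gdef} preserves the energy because the Dirichlet form is local. For a fractional Cameron--Martin norm we therefore do not expect the two phases to have the same constant. For the vacant set of random interlacements, one would need a Poissonian replacement for Lemma \ref{principle}.

\appendix
\section{Appendix}\label{app}

We give here the two proofs that were postponed.

\begin{proof}[Proof of Lemma \ref{good}]
The number of sites and levels involved is polynomial in $N$, while $\ell$ and $L$ grow like positive powers of $N$. It is therefore enough to bound each failure probability by a stretched exponential in $\ell$ or $L$. For (G1) this is Theorem \ref{sharp}(i).

For (G3), apply Theorem \ref{sharp}(ii) at level $h_*-t$, with radii $5\ell$ and $10\ell$, around each site $z\in Q^{(1)}$. Outside an event of stretched exponentially small probability, each $B(z,5\ell)$ contains a connected subset $\Gamma_z$ of the level set with diameter at least $\ell$. Moreover, any two connected subsets of the level set in $B(z,10\ell)$ with diameter at least $\ell$ are joined within $B(z,20\ell)$, which lies in $Q^{(2)}$ for large $N$. Thus $\Gamma_z$ is joined to $\Gamma_{z'}$ when $z$ and $z'$ are adjacent, and $z$ is joined to $\Gamma_z$ when $z\in\Arm(t)$. This gives (G3).

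For (G2), let $m_x(\xi)$ be the maximum of $\min_{y\in\pi}\xi_y$ over paths $\pi$ in $B(x,\ell)$ from $x$ to distance $\ell$. Then $x\in\Arm(t)$ if and only if $m_x\ge h_*-t$. For each $t$, the probability of this event tends to $\Theta(t)$ as $\ell\to\infty$.

Let $b=(\delta\wedge\Theta(\delta))/4$, and choose $\tau\in(0,\delta)$ with $\omega(\tau)\le b$. Take $\tau^{-1}$-Lipschitz functions $\psi_\pm$ such that
\[
\one_{[h_*-t+\tau,\infty)}\le\psi_-\le\one_{[h_*-t,\infty)}\le\psi_+\le\one_{[h_*-t-\tau,\infty)} .
\]
The density of $\Arm(t)$ in $Q$ lies between the two variables $X_\pm=L^{-d}\sum_{x\in Q}\psi_\pm(m_x)$. For large $N$, their means are within $2b$ of $\Theta(t)$.

We have $|m_x(\xi)-m_x(\xi')|\le\max_{B(x,\ell)}|\xi-\xi'|$. By the Cauchy--Schwarz inequality, $X_\pm$ are Lipschitz functions of $\xi|_{Q^{(1)}}$ for the Euclidean norm, with constant $\tau^{-1}(2\ell+1)^{d/2}L^{-d/2}$. The covariance matrix of $\varphi|_{Q^{(1)}}$ has norm at most $\max_x\sum_{y\in Q^{(1)}}g(x,y)\le CL^2$. Gaussian concentration gives
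\[
\pr\big(|X_\pm-\ex X_\pm|>b\big)\le2\exp\big(-c\,b^2\tau^2L^{d-2}\ell^{-d}\big)\le2\exp\big(-c\,b^2\tau^2L^{1/2}\big).
\]
Outside these events the density is within $3b$ of $\Theta(t)$. Since $3b<\delta\wedge\Theta(t)$, both parts of (G2) hold.
\end{proof}

\begin{proof}[Proof of Corollary \ref{largest}]
For $t>0$, let $n=\lceil(t\log R)^{1/\gamma}\rceil$. By Theorem \ref{main3}(i), $\pr(n\le|\Cl|<\infty)=R^{-tJ(a)+o(1)}$. If $tJ(a)>d$, a union bound gives $\pr(V_R\ge n)\to0$.

Suppose that $tJ(a)<d$, and choose $\eta\in(0,1)$ with $tJ(a)<d(1-\eta)$. Let $E_x$ be the event that the component of $x$ has between $n$ and $2n$ sites. It depends only on the field in $B(x,2n)$. By Theorem \ref{main3}(i), applied to $n$ and to $2n$, its probability is $p=R^{-tJ(a)+o(1)}$. Let $Y$ be the number of sites $x\in\lceil R^\eta\rceil\Z^d\cap B(0,R)$ for which $E_x$ occurs. Then $\ex Y\to\infty$.

We use Nelson's hypercontractive inequality \cite{Nelson} in its two-function form. Let $X,X'$ be jointly Gaussian vectors such that every linear functional of $X$ has correlation at most $r$ with every linear functional of $X'$. Then, for Borel sets $A,A'$,
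\[
\pr(X\in A,\ X'\in A')\le\big(\pr(X\in A)\,\pr(X'\in A')\big)^{1/(1+r)} .
\]
The spectral density of $\varphi$ is at least $1/2$, so $\operatorname{Var}(\sum_y\alpha_y\varphi_y)\ge\frac12\sum_y\alpha_y^2$. For the restrictions of $\varphi$ to the balls around two distinct grid points, we can therefore take $r=Cn^dR^{-\eta(d-2)}$. Since $r\log(1/p)\to0$, we get $\pr(E_x\cap E_y)\le(1+o(1))p^2$, uniformly over distinct grid points. Hence $\operatorname{Var}Y\le\ex Y+o((\ex Y)^2)$, and $\pr(V_R\ge n)\ge\pr(Y>0)\to1$.
\end{proof}

\end{document}
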